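\documentclass[12pt]{elsarticle}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\ext}{\mathrm{ext}\,}
\newcommand{\Lim}{\mathrm{Lim}\,}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\tK}{\tilde{K}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{frontmatter}
\title{Haar systems, twisted sums, and extreme points\\ in Hardy and Besov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the Hardy space $H_p$, $0<p<1$, is a $\KK$-space, which answers a question going back to Kalton. In fact, every twisted sum with quotient $H_p$ and locally convex kernel splits. We also prove that every nonempty closed bounded convex subset of $H_p$ has an extreme point. Both questions are then settled for the classical Besov spaces $B^s_{p,q,1}(I^d)$, $0<p<1$, $0<q<\infty$, $0<s<1/p$, including those with trivial dual. Finally, we determine all $\KK$-spaces among the distributional Besov and Triebel-Lizorkin spaces with finite $p,q$.
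\end{abstract}
\end{frontmatter}

\section{Introduction}\label{sec1}

For $0<p<1$, much of what is known about the linear structure of Hardy and Besov spaces comes from Haar-type bases. The Hardy space $H_p=H_p(\mathbb D)$ of the disc is isomorphic to its dyadic counterpart \cite{Wo}, and the distributional spaces $B^s_{p,q}(\mathbb R^d)$, $F^s_{p,q}(\mathbb R^d)$ have unconditional wavelet bases \cite{Tr06}. For the Haar system itself, see \cite{Tr10,GSU}. Oswald \cite{Os} determined its basis properties in the spaces $B^s_{p,q,1}(I^d)$ on the unit cube, defined by first-order moduli of smoothness. In the range
\begin{equation}\label{PR}
0<p<1,\qquad 0<q<\infty,\qquad 0<s<1/p,
\end{equation}
the Haar system is an unconditional basis above the critical line $s=d(1/p-1)$. Below this line there are no nonzero continuous linear functionals at all. Even in $H_p$, the Hahn-Banach theorem fails \cite{DRS}.

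This paper asks how much of the Hahn-Banach and Krein-Milman theorems survives in these spaces. There is a standard formulation of each question, see \cite{KPR,Ka03,CC}.

For quasi-Banach spaces $X,Y$, write $\Ext(X,Y)=0$ if $Y$ is complemented in every quasi-Banach space $Z\supset Y$ with $Z/Y\cong X$. Such a $Z$ is called a twisted sum. If this holds for one-dimensional $Y$, then $X$ is a \emph{$\KK$-space}. Equivalently, whenever $Z/N\cong X$, every continuous linear functional on $N$ extends to $Z$. Next, $X$ has the \emph{Krein-Milman property} if every nonempty closed bounded convex subset of $X$ has an extreme point.

Recall that a $t$-Banach space, $0<t\le1$, is a quasi-Banach space in which $\|\cdot\|^t$ is subadditive. Our main result is the following.

\begin{theo}\label{theo1}
Let $0<p<1$.\\
a) $H_p$ is a $\KK$-space. More generally, let $X$ be one of the spaces $H_p(\mathbb D^n)$, $H_p(\mathbb R^d)$, or $F^s_{p,q}(\mathbb R^d)$ with $s\in\mathbb R$, $0<q<\infty$. Then $\Ext(X,Y)=0$ for every $t$-Banach space $Y$ with $p<t\le1$.\\
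b) $H_p$ has the Krein-Milman property. More generally, let $X$ be a separable closed subspace of $L_p(\mu)$, where $\mu$ is a probability measure. If the closed unit ball of $X$ is compact in the topology induced by a separating sequence of continuous linear functionals, then $X$ has the Krein-Milman property.
\end{theo}

By Montel's theorem, part b) applies to the Hardy and Bergman spaces of the polydisc and the ball, with the Taylor coefficients as functionals. For the spaces studied in \cite{Os} we obtain complete answers to both questions.

\begin{theo}\label{theo2}
Assume (\ref{PR}).\\
a) $B^s_{p,q,1}(I^d)$ is a $\KK$-space if and only if either $s<d(1/p-1)$, or $s>d(1/p-1)$ and $q<1$.\\
b) Let $1<r<1+sp/d$. For every bounded convex set $K\subset B^s_{p,q,1}(I^d)$ there is a weight $0<w\le1$ such that $K$ is bounded in $L_r(I^d,w\,dx)$.\\
c) $B^s_{p,q,1}(I^d)$ has the Krein-Milman property, and each of its compact convex subsets is the closed convex hull of its extreme points.
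\end{theo}

Thus, although the dual is trivial below the critical line, every bounded convex set there has its own separating family of weighted Haar coefficients. Our last result completes the picture for the distributional scales.

\begin{theo}\label{theo3}
Let $0<p,q<\infty$ and $s\in\mathbb R$.\\
a) $B^s_{p,q}(\mathbb R^d)$ is a $\KK$-space if and only if
\begin{equation}\label{Kpq}
\min(p,q)>1,\qquad\mbox{or}\qquad q<1\mbox{ and }p\ne1.
\end{equation}
b) $F^s_{p,q}(\mathbb R^d)$ is a $\KK$-space if and only if $\min(p,q)>1$ or $p<1$.
\end{theo}

We now describe the earlier work. Kalton \cite{Ka78} proved that Banach spaces of nontrivial type are $\KK$-spaces, and that $\ell_p$ and $L_p$, $p<1$, satisfy the conclusion of Theorem \ref{theo1} a). The question whether $H_p$ is a $\KK$-space goes back to that paper. The space $\ell_1$ is not a $\KK$-space \cite{Ka78,Ri}, while $c_0$ and $\ell_\infty$ are \cite{KR}. The condition $p<1$ alone decides nothing: Cabello S\'anchez \cite{Ca} showed that the Schatten classes with $p<1$ are not $\KK$-spaces. The Banach space cases of Theorem \ref{theo3}, and the positive part of Theorem \ref{theo3} a), are easy consequences of \cite{Ka78,Ri}, and are included for completeness.

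Separable dual Banach spaces have the Krein-Milman property by a theorem of Bessaga and Pe{\l}czy\'nski \cite{BP}, see also Namioka \cite{Na}. Theorem \ref{theo1} b) is an analog for subspaces of $L_p$. The classical proofs need convex hulls of small sets to be small, which is false for $p<1$. The Radon-Nikod\'ym property in its differentiability form is not available either, since it fails in every nonlocally convex quasi-Banach space \cite{AAW}. Moreover, $L_p$ contains compact convex sets without extreme points, by the work of Roberts, see \cite{Ro} and \cite[Chapter 9]{KPR}. Kalton \cite{Ka80} constructed Orlicz spaces with trivial dual in which the Krein-Milman theorem holds. Theorem \ref{theo2} c) shows that classical smoothness spaces behave in the same way. To the best of our knowledge, neither assertion about $H_p$ in Theorem \ref{theo1} was known.

Section \ref{sec2} collects definitions and lemmas. The positive and the negative statements on twisted sums are proved in Sections \ref{sec3} and \ref{sec4}, and the statements on convex sets in Section \ref{sec5}. Section \ref{sec6} discusses sharpness.

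\section{Definitions and auxiliary results}\label{sec2}

Scalars may be real or complex. The letter $C$ denotes positive constants whose value may vary, and $|A|$ is the Lebesgue measure of $A$.

\subsection{Function spaces}\label{sec21}

Let $\mathcal D$ be the set of dyadic cubes in $\mathbb R^d$. For $n\ge1$, the space $f^n_{p,q}$ consists of the scalar families $x=(x_R)$, indexed by products $R=\Delta_1\times\dots\times\Delta_n$ with $\Delta_i\in\mathcal D$, such that
$$
\|x\|:=\|\Sigma x\|_{L_p(\mathbb R^{dn})}<\infty,\qquad \Sigma x:=\Big(\sum_R|x_R|^q\chi_R\Big)^{1/q}.
$$
By $f^0_{p,q}$ we mean the scalar field. Let $T_k$ be the partition of $I^d$ into dyadic cubes of side $2^{-k}$, and let $T=\bigcup_{k\ge0}T_k$. We use Hardy spaces and distributional spaces only through the following facts.
\begin{itemize}
\item $H_p(\mathbb D^n)$ has a basis equivalent to the tensor-product Haar system in the square function quasi-norm \cite{Wo,KLW}. Hence it is isomorphic to a coordinate subspace of $f^n_{p,2}$ with $d=1$.
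\item $F^s_{p,q}(\mathbb R^d)$ is isomorphic to a complemented subspace of $f^1_{p,q}$, and $H_p(\mathbb R^d)$ to a complemented subspace of $f^1_{p,2}$ \cite{FJ}.
\item $B^s_{p,q}(\mathbb R^d)\cong\ell_q(\ell_p)$, and $F^s_{p,q}(\mathbb R^d)$ contains a complemented copy of the coordinate subspace of $f^1_{p,q}$ indexed by $T$ \cite[Section 3.1]{Tr06}.
\end{itemize}

Now assume (\ref{PR}), and write $B=B^s_{p,q,1}(I^d)$. Let $S_k$ be the space of functions that are constant on each cube of $T_k$, let $S=\bigcup_kS_k$, and put $E_k(f)=\inf_{g\in S_k}\|f-g\|_p$. By \cite{DP} and \cite[Lemma 1]{Os}, we may define $B$ by
\begin{equation}\label{Bnorm}
\|f\|_B^q:=\|f\|_p^q+\sum_{k\ge0}(2^{ks}E_k(f))^q<\infty .
\end{equation}
With this quasi-norm $B$ is a $\min(p,q)$-Banach space, and $S$ is dense in it. If $s>d(1/p-1)$, the Haar coefficients give an isomorphism
\begin{equation}\label{Iso}
B\cong\Big(\bigoplus_k\ell_p^{n_k}\Big)_{\ell_q},\qquad n_k\to\infty,
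\end{equation}
see \cite[Theorem 3]{Os}.

In the whole range (\ref{PR}) there is a well-known redundant substitute for (\ref{Iso}). Put
$$
\alpha:=1/p-s/d,\qquad a_\Delta:=|\Delta|^{-\alpha}\chi_\Delta,\quad\Delta\in T.
$$
The critical line is $\alpha=1$, and $\alpha>1$ below it. For finitely supported $c=(c_\Delta)_{\Delta\in T}$ set
$$
Uc:=\sum_\Delta c_\Delta a_\Delta,\qquad \|c\|_b^q:=\sum_k\Big(\sum_{\Delta\in T_k}|c_\Delta|^p\Big)^{q/p}.
$$
For each $f\in S$ and each $k$ fix a best approximation $\sigma_kf\in S_k$ in $L_p$. By making this choice for one vector on each line, we arrange that $\sigma_k(\lambda f)=\lambda\sigma_kf$ for all scalars $\lambda$.

\begin{lem}\label{lem1}
We have $\|Uc\|_B\le C\|c\|_b$. Every $f\in S$ equals $Uc$ for a finitely supported $c$ with $\|c\|_b\le C\|f\|_B$.
\end{lem}
{\bf Proof}. The function $g_k=\sum_{\Delta\in T_k}c_\Delta a_\Delta$ satisfies $2^{ksp}\|g_k\|_p^p=\sum_{\Delta\in T_k}|c_\Delta|^p$. Moreover, $\|Uc\|_p^p\le\sum_l\|g_l\|_p^p$ and $E_k(Uc)^p\le\sum_{l>k}\|g_l\|_p^p$. Since $s>0$, the discrete Hardy inequality gives the first claim. For the second, take $g_0=\sigma_0f$ and $g_k=\sigma_kf-\sigma_{k-1}f$. Then $\|g_0\|_p^p\le2\|f\|_p^p$ and $\|g_k\|_p^p\le2E_{k-1}(f)^p$. \hfill$\Box$

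\subsection{Quasi-linear maps}\label{sec22}

Let $X_0$ be a dense subspace of a quasi-Banach space $X$, and let $Y$ be a $t$-Banach space. A map $\Phi:X_0\to Y$ is \emph{quasi-linear} with constant $Q$ if $\Phi(\lambda x)=\lambda\Phi(x)$ for all scalars $\lambda$, and
$$
\|\Phi(x+y)-\Phi(x)-\Phi(y)\|\le Q(\|x\|+\|y\|),\qquad x,y\in X_0 .
$$
It is \emph{trivial} if there is a linear, possibly unbounded, map $L:X_0\to Y$ such that
\begin{equation}\label{Triv}
\|\Phi(x)-Lx\|\le C\|x\|,\qquad x\in X_0 .
\end{equation}
One has $\Ext(X,Y)=0$ if and only if every quasi-linear map $X_0\to Y$ is trivial. In that case (\ref{Triv}) holds with $C=C_0Q$, where $C_0$ does not depend on $\Phi$. The property $\Ext(X,Y)=0$ passes to complemented subspaces of $X$. For these facts see \cite[Section 3]{Ka78}, \cite{KP}, or \cite[Chapter 3]{CC}.

Let $Q\le1$. Induction on $N$ gives
\begin{equation}\label{Fin}
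\Big\|\Phi\Big(\sum_{i=1}^Nx_i\Big)-\sum_{i=1}^N\Phi(x_i)\Big\|\le C_N\max_i\|x_i\|,
\end{equation}
where $C_N$ depends only on $N$, $X$, and $t$. The following estimate, which is uniform in $N$, is essentially due to Kalton \cite{Ka78}.

\begin{lem}\label{lem2}
Let $Q\le1$ and $0<r<t$. Suppose that $x_1,\dots,x_N\in X_0$ and $m_1,\dots,m_N\ge0$ satisfy $\|\sum_{i\in A}x_i\|^r\le\sum_{i\in A}m_i$ for every set of indices $A$. Then
$$
\Big\|\Phi\Big(\sum_ix_i\Big)-\sum_i\Phi(x_i)\Big\|\le C_{r,t}\Big(\sum_im_i\Big)^{1/r}.
$$
\end{lem}
{\bf Proof}. Normalize $\sum_im_i=1$. The two smallest weights satisfy $m_i+m_j\le2/N$. Replace $x_i,x_j$ by $x_i+x_j$, with weight $m_i+m_j$. This preserves the hypothesis, and changes $\sum\Phi(x_l)$ by at most $\|x_i\|+\|x_j\|\le(2/N)^{1/r}$. Repeat until one vector is left. The $t$-th power of the total change is at most $\sum_{k\ge2}(2/k)^{t/r}<\infty$. \hfill$\Box$

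\medskip
For negative results we use Ribe's functional.

\begin{lem}\label{lem3}
Suppose that for infinitely many $n$ there are an operator $V:X\to\ell_1^n$ and vectors $x_1,\dots,x_n,y_1,\dots,y_n\in X$, all bounded independently of $n$, such that
$$
\sum_ix_i=\sum_iy_i,\qquad Vx_i=e_i,\qquad Vy_i=\frac1n(e_1+\dots+e_n).
$$
Then $X$ is not a $\KK$-space. In particular, this is so if $X$ contains uniformly complemented copies of $\ell_1^n$.
\end{lem}
{\bf Proof}. The functional $\rho(a)=\sum_ja_j\log|a_j|-(\sum_ja_j)\log|\sum_ja_j|$ is quasi-linear on $\ell_1^n$ with an absolute constant \cite{Ri}. If $X$ is a $\KK$-space, then $\Phi=\rho\circ V$ satisfies (\ref{Triv}) with $C$ independent of $n$. Since $\sum Lx_i=\sum Ly_i$, we get
$$
n\log n=\Big|\sum_i\Phi(x_i)-\sum_i\Phi(y_i)\Big|\le Cn,
$$
a contradiction. For the last statement take $y_i=n^{-1}\sum_jx_j$. \hfill$\Box$

\subsection{A criterion for extreme points}\label{sec23}

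The use of points of continuity in the next lemma follows \cite{BP,Na}. Condition (iii) takes the place of local convexity. It says that if each of $n$ null sequences has large averages, then an average of one term from each sequence can also be made large.

\begin{lem}\label{lem4}
Let $X$ be a separable $\gamma$-Banach space, and let $K\subset\tK\subset X$ be nonempty convex sets, with $K$ closed in $X$. Let $\tau$ be the topology induced on $\tK$ by a separating sequence of linear functionals on its span. Assume:
\begin{itemize}
\item[(i)] $\tK$ is $\tau$-compact, and $K$ is $\tau$-dense in $\tK$.
\item[(ii)] For each $a\in X$, the function $y\mapsto\|y-a\|$ is $\tau$-lower semicontinuous on $\tK$.
\item[(iii)] There is $\kappa>0$ such that the following holds for all $n\ge1$, $\eps>0$. If $y_{i,k}\to y_i$ in $(\tK,\tau)$ as $k\to\infty$, $i=1,\dots,n$, and $u_{i,k}=y_{i,k}-y_i$ satisfy
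\begin{equation}\label{Rows}
\|u_{i,k_1}+\dots+u_{i,k_n}\|\ge n\eps\qquad\mbox{for all }i,k_1,\dots,k_n,
\end{equation}
then $\|u_{1,k_1}+\dots+u_{n,k_n}\|\ge\kappa n\eps$ for some indices with $\min_ik_i$ arbitrarily large.
\end{itemize}
Then the convex hull of $K\cap\ext\tK$ is $\tau$-dense in $\tK$. In particular, $K$ has an extreme point.
\end{lem}
{\bf Proof}. By separability and (ii), $\tK$ is a countable union of $\tau$-closed sets of arbitrarily small diameter in $X$. By Baire's theorem, the points which have $\tau$-neighborhoods of arbitrarily small diameter form a $\tau$-dense subset of $\tK$. Fix such a point $x$.

The set $(\tK,\tau)$ is a metrizable compact convex subset of a locally convex space. By Choquet's theorem, $x$ is the barycenter of a Borel probability measure $\pi$ concentrated on $\ext\tK$. It suffices to show that $\pi(K)=1$, since then $x$ lies in the $\tau$-closed convex hull of $K\cap\ext\tK$.

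The function $\delta(y)=\inf_{a\in K}\|y-a\|$ is $\tau$-Borel, by (ii) and separability, and vanishes exactly on $K$. Suppose that $A=\{y\in\tK:\delta(y)>\eps\}$ has measure $\theta>0$ for some $\eps>0$. Splitting $\pi$, we write
$$
x=\theta x'+(1-\theta)x'',
$$
where $x''\in\tK$ and $x'$ lies in the $\tau$-closed convex hull of $A$. Choose a $\tau$-open neighborhood $O$ of $x$ of diameter less than $\theta\kappa\eps$. Then
$$
O'=\{y\in\tK:\ \theta y+(1-\theta)x''\in O\}
$$
is a $\tau$-open neighborhood of $x'$ of diameter less than $\kappa\eps$. It contains an average $n^{-1}\sum_{i=1}^ny_i$ of points $y_i\in A$, where repetitions are allowed.

Choose $y_{i,k}\in K$ with $y_{i,k}\to y_i$ in $\tau$. As $K$ is convex and $\delta(y_i)>\eps$, condition (\ref{Rows}) holds. If all $k_i$ are large, the average $n^{-1}\sum_iy_{i,k_i}$ also belongs to $O'$. Hence $\|\sum_iu_{i,k_i}\|<\kappa n\eps$, contrary to (iii). \hfill$\Box$

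\medskip
We record one more elementary fact. If $\epsilon_i$ are independent random signs and $z_i$ are scalars, then
\begin{equation}\label{Max}
\max_i|z_i|^p\le2\,\mathbb E\Big|\sum_i\epsilon_iz_i\Big|^p .
\end{equation}
Indeed, of two sums that differ only in the sign of $z_i$, one has modulus at least $|z_i|$. We will combine this with the observation that if $f_1,\dots,f_n$ lie in a bounded convex subset $K$ of a quasi-Banach space, then
\begin{equation}\label{Signs}
\Big\|\sum_{i=1}^n\epsilon_if_i\Big\|\le C_K\,n
\end{equation}
for all signs. To see this, group the terms with equal sign.

\section{Proofs: Sufficient conditions}\label{sec3}

\subsection{Proof of Theorem \ref{theo1} a)}\label{sec31}

Let $p<t\le1$ and $0<q<\infty$. Let $\Phi$ be a quasi-linear map with $Q\le1$ from the finitely supported elements of $f^n_{p,q}$ into a $t$-Banach space. Subtracting a linear map, we may assume that $\Phi$ vanishes on all unit vectors $e_R$. By Sections \ref{sec21} and \ref{sec22}, it is enough to prove that every such map satisfies
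\begin{equation}\label{Claim}
\|\Phi(x)\|\le C\|x\|,
\end{equation}
with $C$ independent of $\Phi$. Put
\begin{equation}\label{DM}
D_M:=\sup\{\|\Phi(x)\|:\ \|x\|\le1,\ \#\,\mathrm{supp}\,x\le M\}.
\end{equation}
This number is finite by (\ref{Fin}). Fix $\eps\in(0,1)$ with $\eps^{t/p-1}\le1/2$, and let $x$ be as in (\ref{DM}). We will decompose $x$ into a part on which $\Phi$ is already controlled, and coordinate restrictions $y_j$ of $x$ such that
\begin{equation}\label{Small}
\|y_j\|^p\le\eps,\qquad\sum_j\|y_j\|^p\le1 .
\end{equation}
For such pieces,
\begin{equation}\label{Half}
\sum_j\|\Phi(y_j)\|^t\le D_M^t\sum_j\|y_j\|^t\le\eps^{t/p-1}D_M^t\le\tfrac12D_M^t .
\end{equation}
This will give $D_M^t\le C+\frac12D_M^t$ with $C$ independent of $M$ and $\Phi$, which implies (\ref{Claim}).

\smallskip
\emph{Case 1: $q\le p$}. Since $p/q\ge1$, disjointly supported vectors satisfy $\sum_j\|v_j\|^p\le\|\sum_jv_j\|^p$. Order the support of $x$ arbitrarily. Let $y_1$ be the longest initial section of $x$ with $\|y_1\|^p\le\eps$, possibly zero, and let $z_1$ be the next single term of $x$. Continuing with the remaining terms, we get
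$$
x=y_1+z_1+\dots+y_N+z_N+y_{N+1},\qquad\|y_j+z_j\|^p>\eps\quad(j\le N).
$$
Thus $N\le1/\eps$, and (\ref{Small}) holds. Since $\Phi(z_j)=0$, the estimates (\ref{Fin}) and (\ref{Half}) give $\|\Phi(x)\|^t\le C+\frac12D_M^t$.

\smallskip
\emph{Case 2: $q>p$}. Now $f^n_{p,q}$ is a $p$-Banach space, so Lemma \ref{lem2} applies to any finite family, with $r=p$ and $m_i=\|x_i\|^p$. We use induction on $n$. For $n=0$ we have $\Phi=0$.

Let $n\ge1$, and write $x=\sum_\Delta x^\Delta$, where $x^\Delta$ is the restriction of $x$ to the products with first factor $\Delta$. For fixed $\Delta$, these coordinates span a copy of $f^{n-1}_{p,q}$, with the quasi-norm multiplied by $|\Delta|^{1/p}$. The induction hypothesis therefore gives
\begin{equation}\label{Ind}
\|\Phi(x^\Delta)\|\le C\|x^\Delta\| .
\end{equation}
Define
$$
W(\xi):=\int_{\mathbb R^{d(n-1)}}(\Sigma x)(\xi,\eta)^p\,d\eta,\qquad\xi\in\mathbb R^d,
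$$
with no integration if $n=1$. Then
\begin{equation}\label{W}
\int W\le1,\qquad W\ge\|x^\Delta\|^p/|\Delta|\quad\mbox{on }\Delta .
\end{equation}
Consider only the finitely many cubes with $x^\Delta\ne0$. Call such a cube \emph{heavy} if $\int_\Delta W>\eps$, and \emph{light} otherwise.

The minimal heavy cubes are disjoint, so there are at most $1/\eps$ of them. The heavy cubes containing a given minimal one form a chain $\Delta_1\subsetneq\Delta_2\subsetneq\cdots$. With $\Delta_0=\emptyset$, the sets $\Delta_i\setminus\Delta_{i-1}$ are disjoint and have measure at least $|\Delta_i|/2$. By (\ref{W}), $\sum_i\|x^{\Delta_i}\|^p\le2$. Every heavy cube belongs to one of these chains, and hence
$$
\sum_{\Delta\ \mathrm{heavy}}\|x^\Delta\|^p\le2/\eps .
$$
Let $z$ be the sum of the $x^\Delta$ over the heavy cubes. Lemma \ref{lem2} and (\ref{Ind}) yield
\begin{equation}\label{Heavy}
\|\Phi(z)\|^t\le C(2/\eps)^{t/p}+C\sum_{\Delta\ \mathrm{heavy}}\|x^\Delta\|^t\le C\eps^{-t/p}.
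\end{equation}

Let $\Delta'_j$ be the maximal light cubes, and put $y_j=\sum_{\Delta\subset\Delta'_j}x^\Delta$. The cubes $\Delta_j'$ are disjoint and contain no heavy cube, so $x=z+\sum_jy_j$. We have $\Sigma y_j\le\Sigma x$, and $\Sigma y_j$ vanishes for $\xi\notin\Delta'_j$. Thus $\|y_j\|^p\le\int_{\Delta'_j}W$, which gives (\ref{Small}). A second application of Lemma \ref{lem2}, together with (\ref{Half}) and (\ref{Heavy}), shows that
$$
\|\Phi(x)\|^t\le C+\|\Phi(z)\|^t+\sum_j\|\Phi(y_j)\|^t\le C\eps^{-t/p}+\tfrac12D_M^t .
$$
This proves (\ref{Claim}). \hfill$\Box$

\subsection{The case $s<d(1/p-1)$}\label{sec32}

Here $\alpha>1$. We show that $\Ext(B,Y)=0$ for every $t$-Banach space $Y$ with $1/\alpha<t\le1$. Let $\Phi:S\to Y$ be quasi-linear with $Q\le1$.

\smallskip
\emph{Step 1}. There is no basis on which to define the linear part of $\Phi$. We obtain it by dyadic refinement instead, as in the sewing lemma \cite{FP}. For $\Delta\in T_k$ put
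$$
L_n(\Delta):=\sum_{\Delta'\in T_{k+n},\ \Delta'\subset\Delta}\Phi(\chi_{\Delta'}).
$$
Lemma \ref{lem1} gives $\|\chi_{\Delta'}\|_B\le C|\Delta'|^\alpha$. Applying (\ref{Fin}) to the $2^d$ children of each $\Delta'$, we find
$$
\|L_{n+1}(\Delta)-L_n(\Delta)\|^t\le C2^{nd(1-\alpha t)}|\Delta|^{\alpha t}.
$$
Since $\alpha t>1$, the limit $L(\Delta)=\lim_nL_n(\Delta)$ exists, and
\begin{equation}\label{Sew}
\|\Phi(\chi_\Delta)-L(\Delta)\|\le C|\Delta|^\alpha .
\end{equation}
By construction, $L(\Delta)$ is the sum of the values of $L$ at the children of $\Delta$. Therefore $\chi_\Delta\mapsto L(\Delta)$ extends to a linear map $L:S\to Y$.

\smallskip
\emph{Step 2}. The map $\Psi=(\Phi-L)\circ U$ is quasi-linear with respect to $\|\cdot\|_b$. By (\ref{Sew}), it is bounded on the unit vectors $e_\Delta$. Define $D_M$ as in (\ref{DM}), using $\Psi$ and $\|\cdot\|_b$. Again $D_M<\infty$ by (\ref{Fin}).

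Fix $N=2^{nd}$ with $N^{1-\alpha t}\le1/2$. For $\Delta\in T_k$, let $\Delta^1,\dots,\Delta^N$ be its subcubes in $T_{k+n}$. Then $a_\Delta=N^{-\alpha}\sum_ja_{\Delta^j}$. Given $c$ with $\|c\|_b\le1$ and at most $M$ nonzero entries, put
$$
c^j:=N^{-\alpha}\sum_\Delta c_\Delta e_{\Delta^j},\qquad j=1,\dots,N.
$$
The map $\Delta\mapsto\Delta^j$ is injective and raises each level by $n$. So $c^j$ has at most $M$ nonzero entries, and $\|c^j\|_b\le N^{-\alpha}$. Moreover $Uc=U(\sum_jc^j)$, whence $\Psi(c)=\Psi(\sum_jc^j)$. Now (\ref{Fin}) gives
$$
D_M^t\le C+N^{1-\alpha t}D_M^t\le C+\tfrac12D_M^t,
$$
with $C$ independent of $M$. Thus $\|\Psi(c)\|\le C\|c\|_b$ for all finitely supported $c$. By the second part of Lemma \ref{lem1}, $\Phi$ is trivial. \hfill$\Box$

\subsection{The remaining positive cases}\label{sec33}

By Section \ref{sec21}, Theorem \ref{theo3} a) and the case $s>d(1/p-1)$ of Theorem \ref{theo2} a) concern the spaces
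\begin{equation}\label{Mixed}
X=\Big(\bigoplus_k\ell_p^{n_k}\Big)_{\ell_q},\qquad n_k\in\mathbb N\cup\{\infty\},\quad n_k\to\infty .
\end{equation}
We check that (\ref{Kpq}) is sufficient. If $\min(p,q)>1$, then $X$ and $f^1_{p,q}$ have nontrivial type, so both are $\KK$-spaces by \cite[Theorem 2.6]{Ka78}.

Let $q<1$ and $p\ne1$, and let $\Phi$ be a quasi-linear functional on the algebraic sum of the blocks. Since $\ell_p$ is a $\KK$-space \cite{Ka78}, we can subtract a linear functional on each block so that $|\Phi(x)|\le C\|x\|$ there, uniformly in $k$. Lemma \ref{lem2}, with $r=q$ and $t=1$, applied to the block components of a vector, extends this bound to the whole sum. Hence $X$ is a $\KK$-space.

\section{Proofs: Necessary conditions}\label{sec4}

\subsection{The case $s=d(1/p-1)$}\label{sec41}

One example works for all $0<q<\infty$. Define
$$
\Phi(f):=\sum_{k\ge0}\frac1{k+1}\int_{I^d}(f-\sigma_kf)\,dx,\qquad f\in S .
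$$
The sum is finite, and $\Phi$ is homogeneous. Since $\ell_p\subset\ell_1$, on the critical line we have
\begin{equation}\label{Nik}
\|g\|_1\le2^{ks}\|g\|_p,\qquad g\in S_k .
\end{equation}
For $f,g\in S$, the function $h_k=\sigma_k(f+g)-\sigma_kf-\sigma_kg$ lies in $S_k$ and satisfies $\|h_k\|_p^p\le2(E_k(f)^p+E_k(g)^p)$. Hence
$$
|\Phi(f+g)-\Phi(f)-\Phi(g)|\le C\sum_k\frac{2^{ks}(E_k(f)+E_k(g))}{k+1}\le C(\|f\|_B+\|g\|_B),
$$
by H\"older's inequality if $q>1$, and trivially if $q\le1$. So $\Phi$ is quasi-linear.

Let $\Delta\in T_m$, $m\ge1$. Since $\alpha=1$, we have $\int a_\Delta=1$, $\|a_\Delta\|_B\le C$, and $\|a_\Delta\|_p=2^{-ms}$. By (\ref{Nik}), $\|\sigma_ka_\Delta\|_1\le C2^{(k-m)s}$, while $\sigma_ka_\Delta=a_\Delta$ for $k\ge m$. It follows that
$$
\re\Phi(a_\Delta)\ge\log m-C .
$$
If (\ref{Triv}) held, the same lower bound would hold for $\re La_\Delta$. But $\chi_{I^d}$ is the average of the $a_\Delta$, $\Delta\in T_m$. We would get $\re L\chi_{I^d}\ge\log m-C$ for every $m$, which is impossible. Thus $B$ is not a $\KK$-space.

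\subsection{The remaining negative cases}\label{sec42}

Let $X$ be as in (\ref{Mixed}), and suppose that (\ref{Kpq}) fails. If $p=1$ or $q=1$, then $X$ contains uniformly complemented copies of $\ell_1^n$, and Lemma \ref{lem3} applies. Otherwise $p<1<q$. Take a coordinate subspace $\ell_q^n(\ell_p^n)$ of $X$, and define on it
$$
V(v_1,\dots,v_n):=n^{1/q-1}(v_1+\dots+v_n)\in\ell_1^n .
$$
Let $V$ vanish on the other coordinates. H\"older's inequality gives $\|V\|\le1$. With indices taken modulo $n$, the unit vectors
$$
x_i=n^{-1/q}(e_i,\dots,e_i),\qquad y_i=n^{-1/q}(e_{i+1},\dots,e_{i+n})
$$
satisfy the hypotheses of Lemma \ref{lem3}. This completes the proofs of Theorem \ref{theo2} a) and Theorem \ref{theo3} a).

For Theorem \ref{theo3} b), consider the coordinate subspace of $f^1_{p,q}$ indexed by $T$. If $p=1$, each level $T_k$ spans a complemented copy of $\ell_1^{2^{kd}}$, with uniform constants. The only case left is $q\le1<p$. Let $n=2^{md}$, enumerate $T_m$ as $A_1,\dots,A_n$ with indices modulo $n$, and put
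$$
(Vx)_j:=\sum_{\Delta\in T_{m+j}}|\Delta|\,x_\Delta,\qquad j=1,\dots,n .
$$
Then $\|Vx\|_1\le\int_{I^d}\Sigma x\le\|x\|$. Set
$$
x_i=\sum_{\Delta\in T_{m+i}}e_\Delta,\qquad y_i=\sum_{j=1}^n\ \sum_{\Delta\in T_{m+j},\ \Delta\subset A_{i+j}}e_\Delta .
$$
We have $\Sigma x_i=\Sigma y_i=\chi_{I^d}$, and the three identities of Lemma \ref{lem3} hold. This proves Theorem \ref{theo3} b). \hfill$\Box$

\section{Proofs: Extreme points}\label{sec5}

In this section $\Lim$ stands for the iterated limit $\lim_{k_1}\lim_{k_2}\cdots\lim_{k_m}$ over all indices $k_l$ that occur.

\subsection{Proof of Theorem \ref{theo1} b)}\label{sec51}

Let $X\subset L_p(\Omega,\mu)$, and let $\tau$ be the topology induced by the given functionals. Closed balls are $\tau$-compact, so the quasi-norm is $\tau$-lower semicontinuous. Let $K\subset X$ be nonempty, closed, bounded, and convex. Its $\tau$-closure $\tK$ is bounded and convex, and conditions (i) and (ii) of Lemma \ref{lem4} hold. We must verify (iii). We use characteristic functions, in the manner familiar from the stability of $L_p$ \cite{KM}.

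\smallskip
\emph{Step 1}. The set $\{|f|^p:f\in\tK\}$ is uniformly integrable. Otherwise there would be $\delta>0$, functions $f_j\in\tK$, and disjoint sets $A_j$ with $\int_{A_j}|f_j|^p\,d\mu\ge\delta$. Then (\ref{Max}) and (\ref{Signs}) would give
$$
n\delta\le\int\max_{j\le n}|f_j|^p\,d\mu\le Cn^p
$$
for all $n$, which is impossible for $p<1$.

\smallskip
\emph{Step 2}. For $\lambda,z\in\mathbb C$ put $\psi_\lambda(z)=\exp(\mathrm i\,\re(\bar\lambda z))$. By rotation and scaling,
\begin{equation}\label{Levy}
|z|^p=\int_{\mathbb C}(1-\re\psi_\lambda(z))\,d\nu(\lambda),\qquad d\nu(\lambda)=c_p|\lambda|^{-2-p}\,d\lambda,
\end{equation}
where $d\lambda$ is area measure. For $0<\eta<1$ let $R_\eta=\{\eta<|\lambda|<1/\eta\}$. This annulus has finite $\nu$-measure, and its complement contributes to (\ref{Levy}) at most
\begin{equation}\label{Tails}
C\eta^p+C\min(\eta^{2-p}|z|^2,|z|^p).
\end{equation}

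Let $u_{i,k}$ be as in (iii). Passing to a subsequence in $k$, we may assume that for each $i$ the functions $\psi_\lambda(u_{i,k}(\omega))$ converge weakly in every $L_2(\Omega\times R_\eta)$ to a function $\phi_i(\omega,\lambda)$. Then $|\phi_i|\le1$.

Substitute into (\ref{Levy}) a signed sum of at most $2n$ of the $u_{i,k}$, and integrate over $\Omega$. By Step 1, the integral of (\ref{Tails}) tends to zero as $\eta\to0$, uniformly in the indices. On $\Omega\times R_\eta$ we can pass to the limit in one index after another, because $\psi_\lambda(z+z')=\psi_\lambda(z)\psi_\lambda(z')$ and $\psi_\lambda(-z)=\overline{\psi_\lambda(z)}$. Letting $\eta\to0$, we conclude that the following limits exist and satisfy
\begin{eqnarray}
\Lim\Big\|\sum_{i=1}^nu_{i,k_i}\Big\|_p^p&=&\iint\Big(1-\re\prod_{i=1}^n\phi_i\Big)\,d\nu\,d\mu,\label{Lim1}\\
\Lim\Big\|\sum_{l=1}^nu_{i,k_l}-\sum_{l=n+1}^{2n}u_{i,k_l}\Big\|_p^p&=&\iint(1-|\phi_i|^{2n})\,d\nu\,d\mu .\label{Lim2}
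\end{eqnarray}

\smallskip
\emph{Step 3}. In (\ref{Lim2}), the limits in $k_{2n},\dots,k_{n+1}$ are taken first. Since $u_{i,k}\to0$ in $\tau$, lower semicontinuity and (\ref{Rows}) show that (\ref{Lim2}) is at least $(n\eps)^p$. The inequality between the geometric and arithmetic means gives, pointwise,
$$
1-\re\prod_i\phi_i\ \ge\ \frac1n\sum_i(1-|\phi_i|^n)\ \ge\ \frac1{2n}\sum_i(1-|\phi_i|^{2n}).
$$
Therefore (\ref{Lim1}) is at least $(n\eps)^p/2$. So (iii) holds with $\kappa=3^{-1/p}$, and Lemma \ref{lem4} finishes the proof. \hfill$\Box$

\subsection{Proof of Theorem \ref{theo2} b)}\label{sec52}

Let $K\subset B$ be bounded and convex, and put $\beta=d/(d+sp)<1$. Constants may depend on $K$.

\smallskip
\emph{Step 1}. We claim that
\begin{equation}\label{Gain}
\Big\|\max_{i\le n}|f_i|\Big\|_p\le Cn^\beta,\qquad f_1,\dots,f_n\in K .
\end{equation}
Let $\nu_k$ be the measure with density $2^{kd}$ on $\bigcup_{\Delta\in T_k}\Delta\times\Delta$. Subtracting a best approximation from $f$, we see that
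$$
\int|f(x)-f(y)|^p\,d\nu_k(x,y)\le2E_k(f)^p\le2\cdot2^{-ksp}\|f\|_B^p .
$$
Apply this to $f=\sum_i\epsilon_if_i$, and put $G(x,y)=\max_i|f_i(x)-f_i(y)|$. By (\ref{Max}) and (\ref{Signs}), $\int G^p\,d\nu_k\le Cn^p2^{-ksp}$. Hence there are points $y_\Delta\in\Delta$ such that
$$
\sum_{\Delta\in T_k}\int_\Delta G(x,y_\Delta)^p\,dx\le Cn^p2^{-ksp}.
$$
Let $i(\Delta)$ be an index that maximizes $|f_i(y_\Delta)|$. Then
$$
\max_i|f_i(x)|\le|f_{i(\Delta)}(x)|+2G(x,y_\Delta),\qquad x\in\Delta .
$$
There are $2^{kd}$ cubes, and $K$ is bounded in $L_p$, so
$$
\Big\|\max_i|f_i|\Big\|_p^p\le C2^{kd}+Cn^p2^{-ksp}.
$$
Taking the smallest $k\ge0$ with $2^{k(d+sp)}\ge n^p$ gives (\ref{Gain}).

\smallskip
\emph{Step 2}. We now use Nikishin's exhaustion argument \cite{Ni}. Fix $v$ with $r<v<1/\beta$. For $j\ge1$, consider families of disjoint sets $A_1,\dots,A_n\subset I^d$ such that $|A_i|\ge2^{-jv}$, and $|f_i|>2^j$ on $A_i$ for some $f_i\in K$. Necessarily $n\le2^{jv}$. Take such a family with $n$ maximal, possibly the empty one, and let $Z_j$ be its union. By (\ref{Gain}),
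$$
|Z_j|\le C2^{-jp}n^{\beta p}\le C2^{-jp(1-v\beta)},
$$
so $\sum_j|Z_j|<\infty$. By maximality,
$$
|\{|f|>2^j\}\setminus Z_j|<2^{-jv},\qquad f\in K .
$$
The sets $\Omega_J=I^d\setminus\bigcup_{j\ge J}Z_j$ exhaust $I^d$ up to a null set. Since $r<v$, the last inequality implies
$$
M_J:=1+\sup_{f\in K}\int_{\Omega_J}|f|^r\,dx<\infty .
$$
The weight $w=\sum_{J\ge1}2^{-J}M_J^{-1}\chi_{\Omega_J}$ has the required properties. \hfill$\Box$

\subsection{Proof of Theorem \ref{theo2} c)}\label{sec53}

Let $K\subset B$ be nonempty, closed, bounded, and convex, and let $\tK$ be its closure in $L_p$. Each $E_k$ is continuous on $L_p$, so the quasi-norm (\ref{Bnorm}) is lower semicontinuous with respect to $L_p$ convergence. Thus $\tK$ is a bounded convex subset of $B$. It is compact in $L_p$, since $E_k(f)\le C2^{-ks}$ on $\tK$ and $\dim S_k<\infty$.

Apply part b) to $\tK$. Since $r>1$, convergence in $L_p$ within $\tK$ implies convergence in $L_1(w\,dx)$. Hence the functionals
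\begin{equation}\label{Weighted}
f\mapsto\int_\Delta fw\,dx,\qquad\Delta\in T,
\end{equation}
are $L_p$-continuous on $\tK$. They separate points. By compactness, the topology $\tau$ which they induce on $\tK$ is the $L_p$ topology. This gives (i) and (ii) of Lemma \ref{lem4}.

To verify (iii), we use that if $(u_k)$ is bounded in $B$ and tends to zero in $L_p$, then
\begin{equation}\label{Add}
\|f+u_k\|_B^q-\|u_k\|_B^q\to\|f\|_B^q,\qquad f\in B .
\end{equation}
For $f\in S_m$, this holds because $E_l(f+u_k)=E_l(u_k)$ for $l\ge m$, while the finitely many other terms of (\ref{Bnorm}) converge. The general case follows from the density of $S$ and the uniform continuity of $\|\cdot\|_B^q$ on bounded sets.

Let $u_{i,k}$ be as in (iii), and pass to a subsequence such that $\|u_{i,k}\|_B\to b_i$ for each $i$. By (\ref{Add}),
$$
\Lim\|u_{i_1,k_1}+\dots+u_{i_n,k_n}\|_B^q=b_{i_1}^q+\dots+b_{i_n}^q
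$$
for any $i_1,\dots,i_n$. Taking all $i_l$ equal to $i$, we obtain $nb_i^q\ge(n\eps)^q$ from (\ref{Rows}). Taking $i_l=l$, we see that the limit is $\sum_ib_i^q\ge(n\eps)^q$. So (iii) holds with $\kappa=1/2$, and $K$ has an extreme point.

If $K$ is compact in $B$, then $\tK=K$, and $\tau$ coincides with the topology of $B$ on $K$. Lemma \ref{lem4} then shows that $K$ is the closed convex hull of its extreme points. \hfill$\Box$

\section{Remarks and extensions}\label{sec6}

\subsection{Sharpness of Theorem \ref{theo1}}

The condition $t>p$ in part a) cannot be relaxed. Haar functions with disjoint supports span a complemented copy of $\ell_p$ in dyadic $H_p$, and $\Ext(\ell_p,\ell_p)\ne0$ by \cite{KP}. Hence $\Ext(H_p,\ell_p)\ne0$.

The proof of part b) shows that every element of a closed bounded convex set $K\subset H_p$ is a locally uniform limit of convex combinations of extreme points of $K$. One cannot ask for convergence in $H_p$. Indeed,
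$$
K=\{f\mbox{ analytic in }\mathbb D:\ \re f>0,\ f(0)=1\}
$$
is closed, bounded, and convex in $H_p$ for $p<1$. By the Herglotz representation, its extreme points are the functions $(1+\zeta z)/(1-\zeta z)$, $|\zeta|=1$. Their boundary values are purely imaginary almost everywhere. The same is then true throughout their closed convex hull in $H_p$, which therefore misses the constant function $1\in K$.

\subsection{Extension of operators}

Let $N$ be a closed subspace of a quasi-Banach space $Z$ with $Z/N\cong H_p$, and let $Y$ be a $t$-Banach space, $t>p$. Then every bounded operator $A:N\to Y$ extends to $Z$. To see this, note that the space $(Y\oplus Z)/\{(Ax,-x):x\in N\}$ contains $Y$, with quotient $H_p$. By Theorem \ref{theo1} a) it admits a projection onto $Y$, and composing this with the canonical map from $Z$ gives the extension. By Section \ref{sec32}, the same holds if $Z/N\cong B^s_{p,q,1}(I^d)$ and $1/t<1/p-s/d$.

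\subsection{Cases not treated}

The example in Section \ref{sec42} shows that $\ell_2(\ell_p)$, $p<1$, is not a $\KK$-space, although both $\ell_2$ and $\ell_p$ are. We have not considered Besov and Triebel-Lizorkin spaces with an infinite exponent. We also do not know whether the assumption $X\subset L_p(\mu)$ can be removed from Theorem \ref{theo1} b). It enters only through condition (iii) of Lemma \ref{lem4}.

\begin{thebibliography}{99}
\bibitem{AAW} F. Albiac, J. L. Ansorena, P. Wald, Differentiability of Lipschitz curves in $p$-Banach spaces, arXiv:2609.26992.
\bibitem{BP} C. Bessaga, A. Pe{\l}czy\'nski, On extreme points in separable conjugate spaces, Israel J. Math. 4 (1966), 262--264.
\bibitem{Ca} F. Cabello S\'anchez, Nonlinear centralizers in homology II. The Schatten classes, arXiv:1910.08774.
\bibitem{CC} F. Cabello S\'anchez, J. M. F. Castillo, Homological Methods in Banach Space Theory, Cambridge Univ. Press, 2023.
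\bibitem{DP} R. A. DeVore, V. A. Popov, Interpolation of Besov spaces, Trans. Amer. Math. Soc. 305 (1988), 397--414.
\bibitem{DRS} P. L. Duren, B. W. Romberg, A. L. Shields, Linear functionals on $H^p$ spaces with $0<p<1$, J. Reine Angew. Math. 238 (1969), 32--60.
\bibitem{FP} D. Feyel, A. de La Pradelle, Curvilinear integrals along enriched paths, Electron. J. Probab. 11 (2006), 860--892.
\bibitem{FJ} M. Frazier, B. Jawerth, A discrete transform and decompositions of distribution spaces, J. Funct. Anal. 93 (1990), 34--170.
\bibitem{GSU} G. Garrig\'os, A. Seeger, T. Ullrich, Basis properties of the Haar system in limiting Besov spaces, arXiv:1901.09117.
\bibitem{Ka78} N. J. Kalton, The three space problem for locally bounded $F$-spaces, Compositio Math. 37 (1978), 243--276.
\bibitem{Ka80} N. J. Kalton, An $F$-space with trivial dual where the Krein-Milman theorem holds, Israel J. Math. 36 (1980), 41--50.
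\bibitem{Ka03} N. J. Kalton, Quasi-Banach spaces, in: Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, 2003, 1099--1130.
\bibitem{KLW} N. J. Kalton, C. Ler\'anoz, P. Wojtaszczyk, Uniqueness of unconditional bases in quasi-Banach spaces with applications to Hardy spaces, Israel J. Math. 72 (1990), 299--311.
\bibitem{KP} N. J. Kalton, N. T. Peck, Twisted sums of sequence spaces and the three space problem, Trans. Amer. Math. Soc. 255 (1979), 1--30.
\bibitem{KPR} N. J. Kalton, N. T. Peck, J. W. Roberts, An $F$-space Sampler, Cambridge Univ. Press, 1984.
\bibitem{KR} N. J. Kalton, J. W. Roberts, Uniformly exhaustive submeasures and nearly additive set functions, Trans. Amer. Math. Soc. 278 (1983), 803--816.
\bibitem{KM} J.-L. Krivine, B. Maurey, Espaces de Banach stables, Israel J. Math. 39 (1981), 273--295.
\bibitem{Na} I. Namioka, Neighborhoods of extreme points, Israel J. Math. 5 (1967), 145--152.
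\bibitem{Ni} E. M. Nikishin, Resonance theorems and superlinear operators, Russian Math. Surveys 25 (1970), no. 6, 125--187.
\bibitem{Os} P. Oswald, Multivariate Haar systems in Besov function spaces, arXiv:2002.12917.
\bibitem{Ri} M. Ribe, Examples for the nonlocally convex three space problem, Proc. Amer. Math. Soc. 73 (1979), 351--355.
\bibitem{Ro} J. W. Roberts, A compact convex set with no extreme points, Studia Math. 60 (1977), 255--266.
\bibitem{Tr06} H. Triebel, Theory of Function Spaces III, Birkh\"auser, 2006.
\bibitem{Tr10} H. Triebel, Bases in Function Spaces, Sampling, Discrepancy, Numerical Integration, European Math. Soc., 2010.
\bibitem{Wo} P. Wojtaszczyk, $H_p$-spaces, $p\le1$, and spline systems, Studia Math. 77 (1984), 289--320.
\end{thebibliography}

\end{document}
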